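\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{conjecture}{Conjecture}
\newtheorem*{BL}{Hypothesis BL}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\m}{\mathbf m}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\del}{\delta}
\newcommand{\ep}{\epsilon}
\newcommand{\lam}{\lambda}
\newcommand{\sig}{\sigma}

\begin{document}

\title[Discrete Fractional Integrals with Arbitrary Weights]{On Discrete Fractional Integral Operators\\ with Arbitrary Weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The discrete fractional integral along $k$-th powers places the weight $m^{-\lam}$ at the point $m^k$. We show that, off the critical line, its full range of $\ell^p\to\ell^q$ bounds persists when $m^{-\lam}$ is replaced by any sequence in weak $\ell^{1/\lam}$ and $m^k$ by any integer polynomial of degree $k$, with a constant independent of the polynomial. For the weight $m^{-\lam}$ we also obtain the critical line, for every polynomial. We assume the weak Bombieri--Lang conjecture over $\Q$, whose proof has been announced and which also underlies the recent solution of the original problem for $k\ge4$.
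\end{abstract}

\maketitle

\section{Introduction}

Given $P\in\Z[t]$ of degree $k\ge2$ and a weight $w:\Z\to\C$, define for finitely supported $f$
\[ I_{P,w}f(n)=\sum_{m\in\Z}w(m)f(n-P(m)). \]
For $0<\lam<1$, put $w_\lam(m)=m^{-\lam}$ if $m\ge1$ and $w_\lam(m)=0$ otherwise. The choice $P=t^k$, $w=w_\lam$ gives the discrete fractional integral $I_{k,\lam}$ of Stein and Wainger. How much of its $\ell^p\to\ell^q$ theory depends on the particular weight and polynomial?

The expected range for $I_{k,\lam}$ was formulated by Pierce \cite{Pie}.

\begin{conjecture}\label{Conj}
The operator $I_{k,\lam}$ is bounded from $\ell^p(\Z)$ to $\ell^q(\Z)$ exactly when
\newline
(i) $1/q\le 1/p-(1-\lam)/k$,
\newline
(ii) $1/q<\lam$ and $1/p>1-\lam$.
\end{conjecture}

The case $k=2$ is due to Stein and Wainger \cite{SW2,SW3}, Oberlin \cite{Obe}, and Ionescu and Wainger \cite{IW}. For $k\ge3$, Pierce \cite[Theorem 1]{Pie} proved the conjecture when $1-\lam$ is less than about $(\frac32k^2\log k)^{-1}$. Han, Kova\v{c}, Lacey, Madrid and Yang \cite{HKLMY} stated it for all polynomials, and obtained bounds in a region where $1/p-1/q<1/(k^2+k)$; see also \cite{DHV,Gli,Kim}. Very recently Huang and Yu settled Conjecture \ref{Conj} for $k=3$ in \cite{HY3} and for $k\ge4$ in \cite{HY}. The latter paper rests on a representation estimate of Davidson and Wooley \cite{DW}, which is deduced from the weak Bombieri--Lang conjecture over $\Q$:

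\begin{BL}
On a positive-dimensional variety of general type over $\Q$, the rational points are not Zariski dense.
\end{BL}

A proof of this statement has been announced in a recent preprint; we refer to the account in \cite[\S1]{HY}. We have not verified that proof, so we carry the statement as an explicit hypothesis. It is our only input from outside the published literature.

On the real line, the Hardy--Littlewood--Sobolev theorem is a special case of the weak Young inequality, in which only the distribution function of the kernel matters. The corresponding strengthening of Conjecture \ref{Conj} allows any $w$ for which
\[ \|w\|_{1/\lam,\infty}=\sup_{j\ge1}j^{\lam}w^*(j) \]
is finite, where $w^*$ is the decreasing rearrangement of $|w|$. The estimates in the papers above are expressed in terms of the size of $m$, and they do not reach this class, since $w$ may live on a very sparse set. Even for $k=2$ the question contains, up to a factor $N^\ep$, Rudin's conjecture \cite{Rud} that an arithmetic progression of length $N$ contains $O(N^{1/2})$ squares. The best unconditional bound known to us there is $O(N^{3/5+\ep})$, due to Bombieri and Zannier \cite{BZ}.

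Our method makes no reference to the size of $m$. A failure of the expected bound gives a large graph whose edges are labelled by values of $P$. From it we build configurations which are generic points of varieties of general type, and which are too numerous for Hypothesis BL. Walks, as used in \cite{Obe,Kim,DHV,HY}, give general type only up to length $k-2$, and this is too short. We use instead combs when $k\ge4$, chains of quadrilaterals when $k=2$, and ladders together with square arrays of walks when $k=3$.

Several ideas come from elsewhere. The passage from Hypothesis BL to uniform bounds in families is due to Caporaso, Harris and Mazur \cite{CHM}, and in higher dimensions to Abramovich and Voloch \cite{Abr,AV}. The case of curves was applied to additive problems about squares in \cite{CG,AABL,SS}, and the application to sums of $k$ $k$-th powers is that of \cite{DW}. Our configurations were suggested by the rooted trees of Bukh and Conlon \cite{BC}, the blown-up cycles of Janzer \cite{Jan}, and the reflection arguments of Conlon and Lee \cite{CL}.

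\subsection{Summary of results}
Assume Hypothesis BL, and let $P\in\Z[t]$ have degree $k\ge2$. Theorems \ref{thm_main}--\ref{thm_arith} give, respectively:
\begin{itemize}
\item[(1)] the main result,
\[ \|I_{P,w}f\|_{\ell^q}\le C_{k,\lam,p,q}\|w\|_{1/\lam,\infty}\|f\|_{\ell^p} \]
for every $w$ and every $0<\lam<1$, whenever (ii) holds and (i) holds strictly;
\item[(2)] the conjectured $\ell^p$-improving bounds, up to $|S|^\ep$, for the average along $P(S)$, where $S\subset\Z$ is an arbitrary finite set;
\item[(3)] Conjecture \ref{Conj} for $I_{P,w_\lam}$, including equality in (i);
\item[(4)] Rudin's conjecture up to $N^\ep$ in every degree, and Chang's conjecture \cite{Cha} on the additive energy of sets of squares.
\end{itemize}
The constants in (1), (2) and (4) do not depend on the coefficients of $P$. The weight $w_\lam$ shows that the range in (1) is optimal, except possibly for equality in (i). We do not settle that case for general weights. For $P=t^k$, statement (3) is the known result described above.

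\subsection{Outline of the paper}
Section \ref{sec_prelim} reduces (1) to an incidence estimate and introduces the notion of dimension with which we count. Section \ref{sec_gt} gives a linear-algebraic criterion for general type and applies Hypothesis BL. The incidence estimate is proved in Section \ref{sec_config}. Section \ref{sec_circle} treats the critical line, and Section \ref{sec_arith} contains the arithmetic consequences.

\section{Preliminaries}\label{sec_prelim}

\subsection{Reduction to an incidence estimate}
For finite sets $A,B,S\subset\Z$ let
\[ T=T(A,B,S)=\#\{(x,m)\in A\times S: x+P(m)\in B\}. \]
Trivially
\begin{equation}\label{triv}
T\le|S|\min(|A|,|B|),\qquad T\le k|A||B|.
\end{equation}
Put $\theta=k/(2k-1)$, so that $2\theta=1+\theta/k$. Our goal is the estimate
\begin{equation}\label{key}
T\le C_{k,\ep}(|A||B|)^{\theta}|S|^{1-\theta+\ep}\qquad\text{for every }\ep>0.
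\end{equation}

\begin{lemma}\label{lem_red}
Suppose that \eqref{key} holds, and that $1\le p,q\le\infty$ satisfy (ii) and the strict form of (i). Then $\|I_{P,w}f\|_{\ell^q}\le C_{k,\lam,p,q}\|w\|_{1/\lam,\infty}\|f\|_{\ell^p}$.
\end{lemma}

To prove this, write $u=1/p$, $v=1-1/q$ and $t=1-\lam$. The hypotheses say that $u,v>t$ and $u+v>1+t/k$. Geometric means of \eqref{key} and \eqref{triv} give
\[ T\ll\begin{cases}(|A||B|)^t|S|^{1-t+\ep}&\text{if }t\ge\theta,\\
(|A||B|)^t\min(|A|,|B|)^{1+t/k-2t}|S|^{1-t+\ep}&\text{if }t<\theta.\end{cases} \]
In both cases $T\ll|A|^u|B|^v|S|^{\lam+\ep}$. The hypotheses are open conditions, so for some $\eta>0$ we even have
\[ T\ll|A|^{u-\eta}|B|^{v-\eta}|S|^{\lam-\eta}. \]
Now let $\|f\|_{\ell^p}=\|g\|_{\ell^{q'}}=\|w\|_{1/\lam,\infty}=1$. Listing the values of $|f|$ in decreasing order gives $|f|\le\sum_{i\ge0}2^{-iu}1_{A_i}$ with $|A_i|\le2^i$. The same holds for $g$ and $w$, with $v$ and $\lam$ in place of $u$. Hence
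\[ |\langle I_{P,w}f,g\rangle|\ll\sum_{i,j,l\ge0}2^{-\eta(i+j+l)}\ll1, \]
and the lemma follows by duality.

\subsection{Coarse dimension}
We will argue by contradiction from a sequence of counterexamples. These involve polynomials $P_\nu$ of degree $k$, some finite sets, and a scale $N_\nu\to\infty$. To handle the exponents we use Hrushovski's coarse dimension; see \cite{Hru} and \cite[\S2.1]{BB}.

Fix a nonprincipal ultrafilter $\mathcal U$ on the indices $\nu$, and let $K$ be the ultrapower of $\Q$. The $P_\nu$ define a polynomial $P\in K[t]$ of degree $k$. Let $F\subset K$ be the field generated by its coefficients. For an ultraproduct $X\subset K^n$ of sets $X_\nu$, put
\[ \del(X)=\lim_{\mathcal U}\frac{\log|X_\nu|}{\log N_\nu}. \]
Give $K$ a countable language, interpreted by such sets, which includes the ring operations, the coefficients of $P$ and the given sets. For finite tuples $a,c$ from $K$, let $\del(a/c)$ be the infimum of $\del(X)$ over the sets $X\ni a$ definable with parameters $c$. We write $\del(a)$ when $c$ is empty. After a countable enlargement of the language, the following standard properties hold.
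\begin{itemize}
\item[(D1)] We have $\del(a,b/c)=\del(a/b,c)+\del(b/c)$ and $0\le\del(a/b,c)\le\del(a/c)$. If $a$ is algebraic over $F(c)$, then $\del(a/c)=0$.
\item[(D2)] A nonempty set $X$ definable without parameters contains a point $a$ with $\del(a)=\del(X)$.
\item[(D3)] The number $\del(a/b)$ depends only on the type of $(a,b)$. Given $a,b,c$, there is $a'$ such that $(a',b)$ has the same type as $(a,b)$ and $\del(a'/b,c)=\del(a/b)$.
\end{itemize}
Thus $\del$ obeys the rules of conditional entropy. A \emph{copy} of a tuple is a tuple of the same type; it satisfies the same polynomial relations over $F$. When $c$ consists of everything constructed so far, we call $a'$ in (D3) a \emph{fresh copy of $a$ over $b$}.

We use two consequences repeatedly. First, if each element of a list has positive dimension over its predecessors, then the list is algebraically independent over $F$. Second, if $\del(a)<\infty$ and $a_1,a_2$ are subtuples of $a$, then
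\begin{equation}\label{loss}
\del(a_1/a_2,b)-\del(a_1/a_2,b,c)\le\del(a/b)-\del(a/b,c).
\end{equation}
Indeed, $\del(a/b)=\del(a_2/b)+\del(a_1/a_2,b)+\del(a/a_1,a_2,b)$, and none of the three terms increases when $c$ is adjoined.

\section{Varieties of general type}\label{sec_gt}

For $\m=(m_1,\dots,m_n)$ write $P(\m)=(P(m_1),\dots,P(m_n))$. Let $V\subset V_0\subset\A^n$ be linear subspaces defined over $\Q$. We call the pair \emph{admissible} if
\begin{itemize}
\item[(a)] for every nonempty $J\subset\{1,\dots,n\}$, the projection of $V_0$ to the coordinates in $J$ has dimension $r(J)>(1-1/k)|J|$;
\item[(b)] every nonzero subspace $V'\subset V$ satisfies $(k-1)|\operatorname{supp}V'|\ge k\dim V'+2$.
\end{itemize}
Here $\operatorname{supp}V'$ is the set of coordinates that do not vanish identically on $V'$. Condition (a) is automatic when $V_0=\A^n$.

\subsection{Square integrable forms}

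\begin{lemma}\label{lem_gt}
Let $P\in\C[t]$ have degree $k\ge2$, and let $0\ne V\subset V_0$ be admissible. For almost every complex coset $h\in V_0/V$, each irreducible component of $X_h=\{\m\in\C^n:P(\m)\in h\}$ is of general type.
\end{lemma}

For the proof, choose linear coordinates $z=(z',z'')$ on $V_0$ with $V=\{z''=0\}$, and identify $h$ with $z''$. Let $s_1(z),\dots,s_n(z)$ be the original coordinates; by (a), none is identically zero. The map $\m\mapsto z'$ is finite and flat on $X_h$. So for almost every $h$ the open set $X_h^\circ$ where $\prod_iP'(m_i)\ne0$ is dense in $X_h$. This set is smooth, and it carries the nowhere vanishing holomorphic form of top degree
\[ \omega=\frac{dz'}{P'(m_1)\cdots P'(m_n)}. \]
We will show that for almost every $h$
\begin{equation}\label{L2}
\int_{X_h^\circ}(1+|\m|^2)|\omega|^2<\infty.
\end{equation}
This suffices. Square integrable holomorphic forms of top degree extend to any smooth compactification. Hence $\omega,m_1\omega,\dots,m_n\omega$ are canonical forms on a smooth projective model of each component, and their ratios generate its function field.

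Put $\gamma=1-1/k$. By considering $m$ near a critical point and near infinity, we see that $|P'(m)|\gg\min_\xi|P(m)-\xi|^\gamma$, where $\xi$ runs over the critical values of $P$. Also $|m|\ll(1+|P(m)|)^{1/k}$. By Fubini's theorem it is therefore enough to prove, for fixed $R>0$ and $\xi_1,\dots,\xi_n\in\C$, that
\begin{equation}\label{power}
\int_{|z''|\le R}(1+|z|)^{2/k}\prod_{i=1}^n|s_i(z)-\xi_i|^{-2\gamma}\,d\mathrm{vol}(z)<\infty.
\end{equation}

For $\mathbf t\in\Z^n$, let $\Omega_{\mathbf t}$ be the part of the domain where $2^{t_i-1}<|s_i-\xi_i|\le2^{t_i}$ for all $i$, and suppose that it is nonempty. Put $t_+=\max(0,t_1,\dots,t_n)$ and $t_-=\max(0,-t_1,\dots,-t_n)$. For $t\in\Z$ put
\[ J_t=\{i:t_i\le t\},\qquad V(t)=\{s\in V:s_i=0\text{ for all }i\in J_t\}. \]
Assign the weight $t_i$ to the form $s_i$, and the weight $0$ to each coordinate of $z''$. From these forms select a basis of the dual of $V_0$ greedily, in order of increasing weight. For $t<0$ the basis has $r(J_t)$ members of weight at most $t$. For $t\ge0$ it has $\dim V(t)$ members of weight greater than $t$. The volume of $\Omega_{\mathbf t}$ is $O(4^H)$, where $H$ is the total weight of the basis, and so
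\[ H=\sum_{0\le t<t_+}\dim V(t)-\sum_{-t_-\le t<0}r(J_t). \]
On $\Omega_{\mathbf t}$ the integrand is $O(4^{t_+/k-\gamma\sum t_i})$. The contribution of $\Omega_{\mathbf t}$ to \eqref{power} is thus $O(4^{H'})$, with
\[ H'=\sum_{0\le t<t_+}\Big(\dim V(t)-\gamma(n-|J_t|)+\frac1k\Big)-\sum_{-t_-\le t<0}\big(r(J_t)-\gamma|J_t|\big). \]
By (a), each term of the second sum is at least $1/k$. By (b), each term of the first sum with $V(t)\ne0$ is at most $-1/k$. If $V(t)=0$, then $|z|\ll2^t$ on $\Omega_{\mathbf t}$, so $t\ge t_+-O(1)$; there are only $O(1)$ such terms. Hence $H'\le O(1)-(t_++t_-)/k$. The sum over $\mathbf t$ converges, which proves the lemma.

We will check condition (b) by means of graphs. On a directed multigraph, a \emph{flow} is a function on the edges whose inflow and outflow agree at every vertex. A \emph{gradient} is the vector of differences, head minus tail, of a function on the vertices. Cycles and connectivity refer to the underlying undirected graph.

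\begin{lemma}\label{lem_graph}
Let the edges of a directed multigraph $\Gamma$ be indexed by some of the coordinates, and let the other coordinates vanish on $V$. Then (b) holds in each of the following cases.
\begin{itemize}
\item[(1)] $V$ consists of flows, and every connected subgraph on $j+1$ vertices that contains a cycle has at most $kj-2$ edges.
\item[(2)] $V$ consists of gradients, and every partition of the vertices into two nonempty parts is crossed by at least $2k/(k-1)$ edges.
\end{itemize}
\end{lemma}

Indeed, let $U=\operatorname{supp}V'$. In case (1), every component of $U$ contains a cycle. If a spanning forest of $U$ has $j$ edges, then $|U|\le kj-2$ and $\dim V'\le|U|-j$, which gives (b). In case (2), suppose that deleting $U$ from $\Gamma$ leaves $j$ components. Then $1\le\dim V'\le j-1$. Counting the edges that leave each component gives $(k-1)|U|\ge kj\ge k\dim V'+2$.

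\subsection{Applying the hypothesis}
We return to the field $K$. The next proposition is the only place where Hypothesis BL is used directly. It is a version of the uniformity argument of \cite{CHM,AV}.

\begin{prop}\label{prop_rigid}
Assume Hypothesis BL, and let $V\subset V_0$ be admissible. Let $\m\in K^n$ have finite dimension, and suppose that $P(\m)$ is a generic point of $V_0$ over $F$. If $h$ is the class of $P(\m)$ in $V_0/V$, then $\del(\m/h)=0$.
\end{prop}

We need Abramovich's fibered power theorem \cite{Abr}, over number fields as in \cite{AV}. Let $\mathcal W\to\mathcal B$ be a family of varieties over $\Q$ whose geometric generic fibre is integral, of positive dimension and of general type. The theorem states that the main component of some fibre power $\mathcal W^j_{\mathcal B}$ has a dominant rational map to a positive-dimensional variety of general type over $\Q$.

Suppose that $\del(\m/h)>0$; then $V\ne0$. Consider all pairs $(\m',c)$ in which $\m'$ is a copy of $\m$, the tuple $c$ includes the class of $P(\m')$, and $\del(\m'/c)>0$. Choose a pair for which the transcendence degree $g$ of $F(c,\m')$ over $F(c)$ is least, and rename it $(\m,c)$. By (D1), $g\ge1$. After adjoining finitely many algebraic elements to $c$, we may assume that $F(c)$ is algebraically closed in $F(c,\m)$. The locus $W$ of $\m$ over $F(c)$ is then geometrically integral.

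We claim that $W$ is of general type. Embed $F$ in $\C$. Almost every complex coset is generic over $F$, so Lemma \ref{lem_gt} shows that the locus $X$ of $\m$ over $\overline{F(h)}$ is of general type. Choose from $c$ a transcendence basis $c_0$ of $F(c,\m)$ over $F(\m)$. Over $\overline{F(h,c_0)}$, the locus $Z$ of $(c,\m)$ is dominant and generically finite over $X$, so $Z$ is of general type. Now $W$ is a component of the geometric generic fibre of the projection of $Z$ to the locus of $c$. The claim follows from the easy addition inequality $\kappa(Z)\le\kappa(W)+\dim Z-\dim W$ for Kodaira dimension.

Take successive fresh copies $\m_1,\m_2,\dots$ of $\m$ over $c$. Each has positive dimension over $c$ and its predecessors. By minimality, it has transcendence degree $g$ over the field which they generate over $F$. Therefore $F(c,\m_1,\dots,\m_j)$ is the function field of $W^j$.

The field $F(c)$ is finitely generated, and $\Q$ is algebraically closed in $K$. So we may spread $W$ out to a family over a geometrically integral variety over $\Q$. By Abramovich's theorem, $K$ contains the function field of a positive-dimensional variety $Y$ of general type over $\Q$. Thus $Y$ has a $K$-point outside every proper closed subset defined over $\Q$. By \L o\'s's theorem $Y(\Q)$ is Zariski dense, contrary to Hypothesis BL. This proves the proposition.

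\section{The incidence estimate via generic configurations}\label{sec_config}

From now on we assume Hypothesis BL. Suppose that \eqref{key} fails for some $k$ and $\ep$. Choose $P_\nu,A_\nu,B_\nu,S_\nu$ that violate it with the constant $\nu$. Since $T\le|S|(|A||B|)^{1/2}$, we have $|S_\nu|\to\infty$ and $|A_\nu||B_\nu|\le|S_\nu|^{2k}$. Take $N_\nu=|S_\nu|$. By (D2) there is a triple
\[ E=(x,m,y),\qquad y=x+P(m), \]
of finite dimension, with $\del(E)>\theta(\del(x)+\del(y))+(1-\theta)\del(m)$. Write
\[ d=\del(E),\qquad\sig=\del(m),\qquad\al=d-\del(x),\qquad\be=d-\del(y). \]
The last inequality then reads $k(\al+\be)>d+(k-1)\sig$. So \eqref{key} follows from the next statement.

\begin{prop}\label{prop_dim}
Every triple $E=(x,m,x+P(m))$ of finite dimension satisfies
\begin{equation}\label{goal}
k(\al+\be)\le d+(k-1)\sig.
\end{equation}
\end{prop}

Since $\al=\del(m/x)$ and $\be=\del(m/y)$, we have $0\le\al,\be\le\sig\le d$. After exchanging $x$ with $y$ and $P$ with $-P$ if necessary, we may assume that $\al\ge\be$. If $\be=0$, then \eqref{goal} is immediate. So we assume that
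\[ 0<\be\le\al\le\sig. \]

We regard a copy of $E$ as an edge with label $m$, directed from its $x$-vertex to its $y$-vertex. A fresh copy of an edge over one of its vertices attaches a new edge there. Over all earlier data, the new label has dimension $\al$ if we attach at an $x$-vertex, and $\be$ if we attach at a $y$-vertex. In particular, the labels of a tree grown in this way are algebraically independent over $F$. Below, $L$ denotes a large integer.

\subsection{The case $k\ge4$}
Starting from $x$, grow a path $u_0,u_1,\dots,u_{2L+2}$, the \emph{spine}. At each of $u_2,u_4,\dots,u_{2L}$ grow a path of $k-2$ edges, a \emph{tooth}. Let $\m$ be the tuple of all $n$ labels of this comb, and let $V_0=\A^n$.

List the leaves cyclically: $u_0$, then the tips of the teeth in order, then $u_{2L+2}$. The $L+2$ paths between consecutive leaves together traverse each edge once in each direction. Let $\Gamma$ have these paths as its vertices, with each edge of the comb directed from the path that traverses it forwards to the path that traverses it backwards. Let $V$ be the space of flows on $\Gamma$. The net outflow of $P(\m)$ at a vertex of $\Gamma$ is a difference of two leaves. Hence the leaves determine the class of $P(\m)$ modulo $V$.

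The graph $\Gamma$ consists of a path whose edges have multiplicity $k-2$, and one further vertex joined twice to every other. A subgraph on $j+1\ge2$ vertices has at most $(k-2)j$ edges if it omits that vertex. Otherwise it has at most $2j+(k-2)(j-1)$ edges. Both numbers are at most $kj-2$, because $k\ge4$. By Lemma \ref{lem_graph}(1) and Proposition \ref{prop_rigid}, $\del(\m)$ is at most the sum of the dimensions of the leaves.

Each tooth, with the two spine edges before it, contributes $\lceil k/2\rceil\al+\lfloor k/2\rfloor\be$ to $\del(\m/x)$. Its tip has dimension $d-\al$ if $k$ is even, and $d-\be$ if $k$ is odd. Divide by $L$, let $L\to\infty$, and use $\al\ge\be$. For either parity this gives
\begin{equation}\label{comb}
\frac{k+1}{2}(\al+\be)\le d.
\end{equation}
Adding $\frac{k-1}2(\al+\be)\le(k-1)\sig$ yields \eqref{goal}.

\subsection{The case $k=2$}

\begin{lemma}\label{lem_quad}
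Let $k=2$, and let $Q=(m_1,m_2,m_3,m_4)$ have finite dimension and satisfy $P(m_1)-P(m_2)+P(m_3)-P(m_4)=0$. Then $\del(Q/m_i,m_{i+1})=0$ for some $i$ modulo $4$.
\end{lemma}

Suppose instead that all four dimensions are at least $\tau>0$. Choose vertices $z_i\in K$, indexed modulo $4$, with $z_i-z_{i-1}=(-1)^{i-1}P(m_i)$. Replacing $Q$ by a fresh copy over $(m_{i+2},m_{i+3})$ replaces $z_i$ by a new vertex, joined by labelled edges to $z_{i-1}$ and $z_{i+1}$. The two new labels are algebraic over these three vertices. So the new vertex has dimension at least $\tau$ over all earlier data.

Perform $2L$ such replacements, in the order $i=1,3,2,4,1,3,2,4,\dots$, and keep only the new vertices. They form $L$ layers of two vertices each, and consecutive layers are completely joined. Let $\m$ be the tuple of labels of this graph, and direct each edge so that its difference is the value of $P$ at its label. The vertices are algebraically independent, so $P(\m)$ is generic in the space $V_0$ of gradients. Moreover $\del(\m)\ge(2L-1)\tau$, since $\m$ and the first vertex determine all the others.

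A connected subgraph on $j\ge2$ vertices has at most $2j-3$ edges. To see this, note that each vertex has at most two neighbours in the preceding layer. Either the first layer met by the subgraph contains two of its vertices, or it contains one and some vertex of the next layer has just one earlier neighbour. The edge set of such a subgraph has $r(J)=j-1$, and summing over components proves (a).

Let $V$ consist of the gradients of functions that are constant on the first layer and constant on the last. These are the gradients on the graph obtained by merging each of those two layers to a point. Every cut of that graph has at least four edges. Indeed, a cut that splits a layer contains an edge to each of the four vertices in the adjacent layers, and any other cut separates two consecutive layers. So (b) holds by Lemma \ref{lem_graph}(2).

The class of $P(\m)$ modulo $V$ is determined by the differences within the two end layers. Each of these is determined by a copy of $Q$. Proposition \ref{prop_rigid} gives $(2L-1)\tau\le2\del(Q)$, which is false for large $L$. This proves the lemma.

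Now let $E'=(x',m',y)$ be a fresh copy of $E$ over $y$. The path $\pi=(E,E')$ has dimension $d+\be$. Let $\pi'$ be a fresh copy of $\pi$ over $(x,x')$. The resulting quadrilateral satisfies
\begin{equation}\label{C4}
\del(\pi,\pi')\ge2(d+\be)-2(d-\al)=2(\al+\be).
\end{equation}
By Lemma \ref{lem_quad}, its quadruple of labels $Q$ has $\del(Q)\le2\sig$. The quadrilateral is determined by $Q$ and $E$, and $\del(E/Q)\le d-\sig$. Hence $2(\al+\be)\le d+\sig$, which is \eqref{goal}.

\subsection{The case $k=3$}
We first show that
\begin{equation}\label{ladder}
2\al+\be\le d.
\end{equation}
Form the path $\pi$ with vertices $x,y,x'$ as above. Each end vertex has dimension $\be$ over the other two vertices, and
\[ \del(y/x,x')\ge d+\be-2(d-\al)=2\al+\be-d. \]
If \eqref{ladder} fails, all three dimensions are at least some $\tau>0$. We can replace any one vertex by taking a fresh copy of the current path over the other two. Do so in the order $x,y,x',y,x,y,x',y,\dots$, and call the new vertices $x_1,y_1,\dots,x_L,y_L$. They are algebraically independent, and together they have dimension at least $2L\tau$. Since $y_i$ is joined to $x_{i-1},x_i,x_{i+1}$, they form a ladder with rungs $x_iy_i$.

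Let $V_0$ be the space of gradients on the ladder. A connected subgraph on $j\ge2$ vertices has $j-1$ edges if it lies in one rail, and at most $(j-2)+j/2$ edges otherwise. Both numbers are less than $\frac32(j-1)$, so (a) holds. Let $V$ be the space of gradients of functions vanishing at the four end vertices. At least three edges leave any nonempty set of the remaining vertices: four rail edges if it meets both rails, and otherwise two rail edges and a rung. Lemma \ref{lem_graph}(2), with the end vertices merged, gives (b). By Proposition \ref{prop_rigid}, the ladder has dimension zero over its end vertices. Thus $2L\tau\le4d$, which is false for large $L$. This proves \eqref{ladder}.

If $\al+2\be\le2\sig$, then adding this to \eqref{ladder} gives \eqref{goal}. It remains to treat the case
\begin{equation}\label{dense}
\mu:=2\sig-\al-\be<\be.
\end{equation}
Here we glue walks along their labels.

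Build a chain of edges $E_1,\dots,E_{5L+10}$. Start with $E_1=E$, and let $E_{j+1}$ be a fresh copy of $E_j$ over the coordinate shown below.
\[ \begin{array}{c|ccccc}
j\bmod5&1&2&3&4&0\\\hline
\text{common coordinate}&y&x&y&x&m\\
\text{increment in dimension}&\be&\al&\be&\al&d-\sig
\end{array} \]
The dimension of any consecutive segment is $d$ plus the increments inside it. For $1\le i\le L$ call $C_i=(E_{5i+1},\dots,E_{5i+5})$ a \emph{cell}, and call $(C_1,\dots,C_L)$ a \emph{row}. A cell is a walk of dimension $d+2\al+2\be$. If its labels are $m_1,\dots,m_5$, then its end vertices differ by
\begin{equation}\label{cell}
P(m_1)-P(m_2)+P(m_3)-P(m_4)+P(m_5).
\end{equation}
The fifth label of each cell is the first label of the next.

\begin{lemma}\label{lem_row}
Assume \eqref{dense}. Let $\mathbf u$ be the tuple of second labels of the cells in a row, or the tuple of fourth labels. The other labels of the row can be listed so that each has positive dimension over $\mathbf u$ and its predecessors.
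\end{lemma}

For the proof, let $O_i$ be the chain with $E_{5i},\dots,E_{5i+6}$ removed. It consists of two segments, and the eight increments that are lost add up to $2d+3\al+3\be-2\sig$. Together $O_i$ and $C_i$ determine the whole chain, since an edge is determined by its label and one vertex. Hence
\begin{equation}\label{cellloss}
\del(C_i/O_i)\ge d+3\al+3\be-2\sig=\del(C_i)-\mu.
\end{equation}
Within $C_i$, each of
\[ \del(m_3/m_2),\quad\del(m_4/m_2,m_3),\quad\del(m_3/m_4),\quad\del(m_2/m_3,m_4) \]
is at least $\be$. Indeed, by the formula for segments, this is true even if we condition on the corresponding whole edges. By \eqref{loss} and \eqref{cellloss}, each is still at least $\be-\mu>0$ when we condition on $O_i$ as well. Now $O_i$ contains the three middle labels of every other cell. So we may list the middle labels not in $\mathbf u$ cell by cell, taking $m_3$ first in each cell.

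There remains the common label of $E_{5i}$ and $E_{5i+1}$, for $1\le i\le L+1$. Removing these two edges loses the increments $\al$, $d-\sig$ and $\be$. As before, their label has dimension at least $\al+\be-\sig=\sig-\mu>0$ over the rest of the chain. We may therefore list these labels last, and the lemma is proved.

Now form an $L\times L$ array of cells. Its first row is the one just constructed. Each later row is a fresh copy of the preceding one, alternately over its fourth labels and over its second labels. The array has dimension at least
\begin{equation}\label{array}
L^2(d+2\al+2\be-2\sig).
\end{equation}
Let $\m$ be its tuple of $n$ labels, with each shared label listed once. The labels of the first row are algebraically independent, as we see by reading along the chain. Apply Lemma \ref{lem_row} to each later row. By \eqref{loss} and freshness, the dimensions in that lemma do not change when we also condition on the earlier rows. Hence all of $\m$ is algebraically independent, and $P(\m)$ is generic in $V_0=\A^n$.

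Apart from $4L$ labels on the boundary, every label other than a third label is shared by two adjacent cells. It has the same sign in the two sums \eqref{cell}. Let $V$ be the space on which the boundary coordinates vanish, as does the alternating sum of the five coordinates of each cell. Multiply the equation of the cell in position $(i,j)$ by $(-1)^{i+j}$. Then $V$ is the space of flows on the square grid of cells, with one further vertex joined to each cell by its third label.

Any $j\ge1$ points of a square grid span at most $j-1$ horizontal and $j-1$ vertical edges. With the further vertex they therefore span at most $3j-2$ edges. A subgraph on $j+1$ vertices that omits the further vertex has at most $2j$ edges, and $2j\le3j-2$ if it contains a cycle. So Lemma \ref{lem_graph}(1) applies.

By Proposition \ref{prop_rigid}, the array has dimension zero over the boundary labels and the end vertices of the cells. Its dimension is thus at most $4L\sig+L^2(2d-\al-\be)$. Comparing this with \eqref{array} and letting $L\to\infty$ gives $3(\al+\be)\le d+2\sig$. This completes the proof of Proposition \ref{prop_dim}.

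\subsection{The operator bounds}
We have now established \eqref{key}. Lemma \ref{lem_red} turns it into our main theorem.

\begin{thm}\label{thm_main}
Assume Hypothesis BL. Let $k\ge2$ and $0<\lam<1$, and let $1\le p,q\le\infty$ satisfy
\newline
(i$'$) $1/q<1/p-(1-\lam)/k$,
\newline
(ii) $1/q<\lam$ and $1/p>1-\lam$.
\newline
Then for every $P\in\Z[t]$ of degree $k$ and every weight $w$,
\[ \|I_{P,w}f\|_{\ell^q}\le C_{k,\lam,p,q}\|w\|_{1/\lam,\infty}\|f\|_{\ell^p}. \]
\end{thm}

Take $w=|S|^{-1}1_S$, $(1/p,1/q)=(\theta,1-\theta)$ and $\lam=1-\theta+\ep$. The resulting average has norm $O(|S|^{-\theta+\ep})$. Its norm is at most $1$ on $\ell^1$ and on $\ell^\infty$, and at most $k/|S|$ from $\ell^1$ to $\ell^\infty$. Riesz--Thorin interpolation gives the following.

\begin{thm}\label{thm_avg}
Assume Hypothesis BL. For $P\in\Z[t]$ of degree $k\ge2$, any finite nonempty $S\subset\Z$, and $1\le p\le q\le\infty$,
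\[ \Big\|\frac1{|S|}\sum_{m\in S}f(\cdot-P(m))\Big\|_{\ell^q}\le C_{k,\ep}|S|^{\ep-\min\{k(1/p-1/q),\,1/p,\,1/q'\}}\|f\|_{\ell^p}. \]
\end{thm}

\section{The critical line via the circle method}\label{sec_circle}

For the weight $w_\lam$ the loss of $\ep$ can be removed by the circle method, as was done for monomials in \cite{HY}. In this section constants may depend on $P$. If $P=c_2t^2+c_1t+c_0$, then $4c_2P(m)$ differs from $(2c_2m+c_1)^2$ by a constant. After a dilation and a translation, $I_{P,w_\lam}$ is then dominated by a multiple of $I_{2,\lam}$ plus the identity, and the known case $k=2$ applies. So let $k\ge3$, and put $s=2k-1$.

Let $T_Nf=\sum_{m=1}^Nf(\cdot-P(m))$, with multiplier $S_N(\xi)=\sum_{m=1}^Ne^{-2\pi iP(m)\xi}$. Let $\mathfrak M$ be the union of the arcs $|\xi-a/r|\le N^{1/4-k}$ with $r\le N^{1/4}$ and $(a,r)=1$. Apply Dirichlet's theorem to the leading coefficient of $\xi P$, and then Weyl's inequality \cite[Lemma 2.4]{Vau}. This gives $S_N\ll N^{1-c}$ off $\mathfrak M$, for some $c>0$. On $\mathfrak M$, by \cite[Theorems 7.2 and 7.3]{Vau},
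\[ S_N(a/r+\zeta)\ll N|G(a/r)|(1+N^k|\zeta|)^{-1/k}+N^{1/2}, \]
where $G(a/r)=r^{-1}\sum_{m=1}^re^{-2\pi iP(m)a/r}$.

Let $\varpi$ be a prime not dividing $a$. Weil's bound gives $G(a/\varpi)\ll\varpi^{-1/2}$. For $j\ge2$ only the classes with $\varpi\mid P'(m)$ contribute, so $G(a/\varpi^j)\ll\varpi^{-1}$. Also $G(a/\varpi^j)\ll\varpi^{-j(1/k-\ep)}$ by \cite[Theorem 7.1]{Vau}. The Euler factor at $\varpi$ of $\sum_r\sum_{(a,r)=1}|G(a/r)|^s$ is therefore
\[ 1+O\Big(\varpi^{1-s/2}+\varpi^{k-s}+\sum_{j>k}\varpi^{j(1-s/k+s\ep)}\Big)=1+O(\varpi^{-3/2}), \]
and the series converges. Since $s>k$ and $|\mathfrak M|\ll N^{3/4-k}$, it follows that
\[ \int_{\mathfrak M}|S_N(\xi)|^s\,d\xi\ll N^{s-k}. \]

Put $p_0=1/\theta$, so that $1/p_0-1/p_0'=1/s$. By the Hausdorff--Young and H\"older inequalities, the operator with multiplier $S_N1_{\mathfrak M}$ has norm $O(N^{1-k/s})$ from $\ell^{p_0}$ to $\ell^{p_0'}$. Its norm on $\ell^2$ is at most $N$. By Theorem \ref{thm_avg} and the minor arc bound, the corresponding norms of the rest of $T_N$ are $O(N^{1-k/s+\ep})$ and $O(N^{1-c})$. Interpolating each part, with $\ep$ small, we obtain
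\begin{equation}\label{sharp}
\|T_N\|_{\ell^p\to\ell^q}\ll N^{1-k(1/p-1/q)}
\end{equation}
for $q=p'$ and $p_0<p\le2$. Interpolation with the trivial bound for $p=q$ extends \eqref{sharp} to all $(1/p,1/q)$ in the open triangle with vertices $(0,0)$, $(1,1)$ and $(\theta,1-\theta)$.

A point satisfying (ii), with equality in (i), lies in this triangle. Apply \eqref{sharp} with $1/p$ replaced by $1/p\pm\eta$ for a small $\eta>0$. For finite nonempty sets $A,B$ we get
\[ \langle I_{P,w_\lam}1_A,1_B\rangle\ll|A|^{1/p}|B|^{1/q'}\sum_{N=2^j}\min\Big(\frac{|A|}{N^k},\frac{N^k}{|A|}\Big)^{\eta}\ll|A|^{1/p}|B|^{1/q'}. \]
So restricted weak type holds along an open segment of slope one, on which $p<q$. The Marcinkiewicz theorem \cite[Chapter V]{StW} gives strong type there. Conversely, (i) is necessary by testing on long intervals, and (ii) by testing the operator and its adjoint on a point mass. Together with Theorem \ref{thm_main}, this proves:

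\begin{thm}\label{thm_line}
Assume Hypothesis BL. Let $P\in\Z[t]$ have degree $k\ge2$, and let $0<\lam<1$. Then $I_{P,w_\lam}$ is bounded from $\ell^p(\Z)$ to $\ell^q(\Z)$ if and only if (i) and (ii) hold.
\end{thm}

\section{Relation to problems of Rudin and Chang}\label{sec_arith}

We close with three counting statements. First, suppose that $P(S)$ lies in an arithmetic progression $R$ of length $N$. Taking $A=R$ and $B=R+R$ in \eqref{key} gives $N|S|\ll N^{2\theta}|S|^{1-\theta+\ep}$. Hence $|S|\ll N^{1/k+\ep}$ for every $\ep>0$.

Second, let $k=2$. Suppose that $P(m_1)+P(m_3)=P(m_2)+P(m_4)$ has more than $|S|^{2+\ep}$ solutions in $S$, along a sequence of pairs $(P,S)$ with $|S|\to\infty$. Then (D2) gives a quadruple with $\del(Q)>2$ and all $\del(m_i)\le1$. This contradicts Lemma \ref{lem_quad}.

Third, suppose that more than $|A|^{1+1/k+\ep}$ pairs in $A$ differ by a value of $P$, along a sequence with $|A|\to\infty$. With $N_\nu=|A_\nu|$ we obtain a triple with $d>1+1/k$ and, by symmetry, $\al\ge\be\ge d-1$. For $k\ge4$ this contradicts \eqref{comb}. For $k=2$, any three vertices of the quadrilateral in \eqref{C4} have dimension at most $d+\al$. The fourth therefore has dimension at least $\al+2\be-d\ge2d-3>0$ over them. So no two consecutive labels can satisfy the conclusion of Lemma \ref{lem_quad}, again a contradiction. We have shown:

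\begin{thm}\label{thm_arith}
Assume Hypothesis BL, and let $P\in\Z[t]$ have degree $k\ge2$. The following hold with constants depending only on $k$ and $\ep$.
\begin{itemize}
\item[(1)] An arithmetic progression of length $N$ contains $O(N^{1/k+\ep})$ elements of $P(\Z)$.
\item[(2)] If $k=2$, then every finite $S\subset\Z$ satisfies
\[ \int_0^1\Big|\sum_{m\in S}e^{2\pi iP(m)\xi}\Big|^4d\xi\ll|S|^{2+\ep}. \]
\item[(3)] If $k\ne3$, then among any $N$ integers there are $O(N^{1+1/k+\ep})$ pairs whose difference lies in $P(\Z)$.
\end{itemize}
\end{thm}

For squares, part (2) is Chang's conjecture \cite{Cha}. It is the form, for arbitrary sets, of the case $k=2$ of Hypothesis $K^*$ discussed in \cite{Pie}. Weaker power savings were obtained from Hypothesis BL in \cite{CG,SS}.

Two limitations remain. All four theorems depend on Hypothesis BL, and their constants are ineffective. Moreover, Theorem \ref{thm_main} omits equality in (i) for general weights. By the first argument of this section, that case would remove the $\ep$ from Theorem \ref{thm_arith}(1), and so would prove Rudin's conjecture in its exact form.

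\begin{thebibliography}{99}

\bibitem{Abr} D. Abramovich, \emph{A high fibered power of a family of varieties of general type dominates a variety of general type}, Invent. Math. \textbf{128} (1997), 481--494.

\bibitem{AV} D. Abramovich and J. F. Voloch, \emph{Lang's conjectures, fibered powers, and uniformity}, New York J. Math. \textbf{2} (1996), 20--34.

\bibitem{AABL} N. Alon, O. Angel, I. Benjamini and E. Lubetzky, \emph{Sums and products along sparse graphs}, Israel J. Math. \textbf{188} (2012), 353--384.

\bibitem{BB} M. Bays and E. Breuillard, \emph{Projective geometries arising from Elekes--Szab\'o problems}, Ann. Sci. \'Ec. Norm. Sup\'er. \textbf{54} (2021), 627--681.

\bibitem{BZ} E. Bombieri and U. Zannier, \emph{A note on squares in arithmetic progressions, II}, Rend. Lincei Mat. Appl. \textbf{13} (2002), 69--75.

\bibitem{BC} B. Bukh and D. Conlon, \emph{Rational exponents in extremal graph theory}, J. Eur. Math. Soc. \textbf{20} (2018), 1747--1757.

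\bibitem{CHM} L. Caporaso, J. Harris and B. Mazur, \emph{Uniformity of rational points}, J. Amer. Math. Soc. \textbf{10} (1997), 1--35.

\bibitem{Cha} M.-C. Chang, \emph{On problems of Erd\H{o}s and Rudin}, J. Funct. Anal. \textbf{207} (2004), 444--460.

\bibitem{CG} J. Cilleruelo and A. Granville, \emph{Lattice points on circles, squares in arithmetic progressions and sumsets of squares}, in Additive Combinatorics, CRM Proc. Lecture Notes \textbf{43} (2007), 241--262.

\bibitem{CL} D. Conlon and J. Lee, \emph{Finite reflection groups and graph norms}, Adv. Math. \textbf{315} (2017), 130--165.

\bibitem{DW} M. Davidson and T. D. Wooley, \emph{Bombieri--Lang, Hypothesis $K^*$, and Waring's problem}, Hexagon 2612.01182v2 (2026), as cited in \cite{HY}.

\bibitem{DHV} S. Dendrinos, K. Hughes and M. Vitturi, \emph{Some subcritical estimates for the $\ell^p$-improving problem for discrete curves}, arXiv:2012.06247.

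\bibitem{Gli} J. Glidewell, \emph{$\ell^p$-improving for discrete fractional integrals and averages on the moment curve}, arXiv:2611.23137.

\bibitem{HKLMY} R. Han, V. Kova\v{c}, M. T. Lacey, J. Madrid and F. Yang, \emph{Improving estimates for discrete polynomial averages}, J. Fourier Anal. Appl. \textbf{26} (2020), Paper No. 42.

\bibitem{Hru} E. Hrushovski, \emph{On pseudo-finite dimensions}, Notre Dame J. Form. Log. \textbf{54} (2013), 463--495.

\bibitem{HY3} L. Huang and Y. Yu, \emph{Sharp discrete fractional integrals and improving estimates for cubic averages}, arXiv:2612.30128.

\bibitem{HY} L. Huang and Y. Yu, \emph{Sharp discrete fractional integrals and improving estimates for averages along higher powers}, arXiv:2612.32825.

\bibitem{IW} A. D. Ionescu and S. Wainger, \emph{$L^p$ boundedness of discrete singular Radon transforms}, J. Amer. Math. Soc. \textbf{19} (2006), 357--383.

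\bibitem{Jan} O. Janzer, \emph{Rainbow Tur\'an number of even cycles, repeated patterns and blow-ups of cycles}, Israel J. Math. \textbf{253} (2023), 813--840.

\bibitem{Kim} J. Kim, \emph{On discrete fractional integral operators and related Diophantine equations}, Math. Res. Lett. \textbf{22} (2015); arXiv:1106.0203.

\bibitem{Obe} D. M. Oberlin, \emph{Two discrete fractional integrals}, Math. Res. Lett. \textbf{8} (2001), 1--6.

\bibitem{Pie} L. B. Pierce, \emph{On discrete fractional integral operators and mean values of Weyl sums}, Bull. Lond. Math. Soc. \textbf{43} (2011), 597--612.

\bibitem{Rud} W. Rudin, \emph{Trigonometric series with gaps}, J. Math. Mech. \textbf{9} (1960), 203--227.

\bibitem{SS} I. D. Shkredov and J. Solymosi, \emph{The uniformity conjecture in additive combinatorics}, SIAM J. Discrete Math. \textbf{35} (2021), 307--321.

\bibitem{SW2} E. M. Stein and S. Wainger, \emph{Discrete analogues in harmonic analysis II: fractional integration}, J. Anal. Math. \textbf{80} (2000), 335--355.

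\bibitem{SW3} E. M. Stein and S. Wainger, \emph{Two discrete fractional integral operators revisited}, J. Anal. Math. \textbf{87} (2002), 451--479.

\bibitem{StW} E. M. Stein and G. Weiss, \emph{Introduction to Fourier Analysis on Euclidean Spaces}, Princeton University Press, 1971.

\bibitem{Vau} R. C. Vaughan, \emph{The Hardy--Littlewood Method}, 2nd ed., Cambridge University Press, 1997.

\end{thebibliography}

\end{document}
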